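# The Eisenbud–Goto conjecture for toric varieties of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in each projective space all but finitely many toric varieties satisfy the Eisenbud–Goto regularity bound. No hypothesis of simpliciality, smoothness or normality is made. We also prove that every projective toric variety of dimension $d$ and degree $N$ has regularity at most $(d+1)(N-1)$, and less than $2N^2$.

## 1. Introduction

Let $A\subset\mathbb Z^d$ be a set of $n$ points that affinely generates $\mathbb Z^d$, and let $\Bbbk$ be any field. The toric variety $X=X_A\subset\mathbb P^{n-1}$ has dimension $d$, codimension $c=n-1-d$ and degree $N=d!\operatorname{vol}(\operatorname{conv}A)$. Eisenbud and Goto [EG] conjectured that
$$\operatorname{reg}\Bbbk[X]\le N-c \tag{EG}$$
for every nondegenerate projective variety. This is false in general [MP], even for surfaces in $\mathbb P^4$ [HK]. The toric case is a long-standing open problem [S2, CH].

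**Previous results.** The bound (EG) is known for arithmetically Cohen–Macaulay varieties [EG], for curves [GLP], and for toric varieties of codimension two [PS]. For *simplicial* toric varieties it is known in several cases, including the smooth [HH] and seminormal [Ni] ones, and that of one singular point in dimension at least three [GGG]. Hoa and Stückrad [HS] proved a bound of order $d(N-c)$ in the simplicial case.

For arbitrary toric varieties, the best bound I know of is Sturmfels' bound of order $ncN$ ([S2, Theorem 4.5], [PS]). In terms of the degree alone it is the bound $N^N(N-1)$ of Caviglia and Hilmer [CH].

**New results.**

**Theorem 1.** *For every $n$ there is $N_0(n)$ such that every toric variety $X_A\subset\mathbb P^{n-1}$ of degree at least $N_0(n)$ satisfies* (EG). *Hence* (EG) *has at most finitely many toric exceptions in each projective space.*

**Theorem 2.** *Every projective toric variety satisfies*
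$$\operatorname{reg}\Bbbk[X]\le (d+1)(N-1)\qquad\text{and}\qquad \operatorname{reg}\Bbbk[X]\le(2N-1)(N-1).$$

The proof of Theorem 1 uses compactness and gives no value for $N_0(n)$. I do not prove that there are no exceptions.

**Corollary 3.** *Suppose that $t\ge(d+1)(N-1)$, or that $N\ge N_0(n)$ and $t\ge N-c$. Then the size of the $t$-fold sumset $tA$ is given by Khovanskii's polynomial, and*
$$tA=\bigcap_{v\text{ vertex of }\operatorname{conv}A}\bigl(tv+\mathbb N(A-v)\bigr).$$

Indeed, all local cohomology of $\Bbbk[X]$ vanishes in degrees $t\ge\operatorname{reg}\Bbbk[X]$, and the right side indexes a basis of $H^0(\mathcal O_X(t))$. In terms of $N$, the previous general thresholds were $n^2N$ for the first assertion and a bound quadratic in $N$ for the second [GSW].

The main new tool is Lemma 4, which bounds integer programming gaps by a volume. Theorem 2 follows from it by a homotopy argument. For Theorem 1 we first show that all syzygies have degree at most $(1+o(1))N$, and then determine the near-extremal configurations.

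## 2. Lattices and volumes

For the induction we allow any subgroup $L\subset\mathbb Z^n$ of vectors with coordinate sum zero, saturated or not. Put $\Gamma=\mathbb Z^n/L$, let $a_i\in\Gamma$ be the class of $e_i$, and let $S=\sum\mathbb Na_i$. Convexity and linear independence refer to $\Gamma\otimes\mathbb R$, whose dimension is $d+1$. Let $K$ be the cone spanned by the $a_i$.

Write $h=h^+-h^-$ and $\deg h=\sum h_i^+$. The *fibre* of $b\in S$ is $\mathcal F_b=\{p\in\mathbb N^n:\sum p_ia_i=b\}$, and its degree is $\deg b=\sum p_i$. The *real fibre* is $(p+\mathbb RL)\cap\mathbb R^n_{\ge0}$.

The supports of the points of $\mathcal F_b$ generate a simplicial complex $\Delta_b$. The multigraded Betti numbers of $\Bbbk[S]$ are
$$\beta_{i,b}=\dim\tilde H_{i-1}(\Delta_b;\Bbbk)$$
[MS, Theorem 9.2]. A *Markov move* is a difference of two points of some $\mathcal F_b$ whose supports lie in different components of $\Delta_b$. There are finitely many Markov moves, and they connect every fibre.

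For $J\subset[n]$ put $L_J=L\cap\mathbb Z^J$ and $a_J=(a_i)_{i\in J}$. Let $L/J$ be the image of $L$ when the coordinates in $J$ are *merged*, that is, replaced by their sum. An index is *idle* if its coordinate vanishes on $L$. Deleting an idle index does not change the regularity, degree or codimension.

Normalize volume so that a simplex $a_\sigma$ has volume $N_\sigma=[\Gamma:\mathbb Za_\sigma]$. This is, up to sign, the complementary maximal minor of a basis of $L$. Let $N(L)$ be the volume of $P=\operatorname{conv}(a_i)$.

For $w\in\mathbb R^n$, viewed as a linear form, let $V(L,w)$ be the $(d+1)$-dimensional volume of the lifted polytope $\operatorname{conv}\{(a_i,w_i)\}$. It is normalized so that a pyramid of height one over $a_\sigma$ has volume $N_\sigma$, and it depends only on $w|_L$. We use four facts.

**(V1)** $N(L)\asymp\det L$, with constants depending only on $n$. Also $N(\mathbb ZC)=\deg C$.

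**(V2)** Neither $N$ nor $V$ increases when $L$ is replaced by $L_J$. Both are multiplied by the index when $L$ is replaced by a sublattice of finite index.

These follow from the description by minors. In (V2), first enlarge $J$ until $a_J$ spans, without changing $L_J$.

**(V3)** $N(L)\ge N(L_J)\,N(L/J)$.

Indeed, sorting the elements of $S$ by their class modulo $\mathbb Za_J$ gives the coefficientwise inequality of Hilbert series $H_L(x)\ge H_{L_J}(x)\cdot(1-x)H_{L/J}(x)$. Both sides have a pole of order $d+1$ at $1$, and $N(L)=\lim_{x\to1}(1-x)^{d+1}H_L(x)$.

**(V4)** Let $\chi=\max\{w(h):h\in\mathbb RL,\ \deg h\le1\}$, the length of a longest vertical chord of the lifted polytope. Then $\chi N(L)\le V(L,w)$. If equality holds and $\chi>0$, the longest chord is unique.

Indeed, chord length is a concave function on $P$, so the region under its graph contains a cone of height $\chi$ over $P$. Note also that, by Hahn–Banach, $w|_L$ is represented by a vector in $[0,\chi]^n$.

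## 3. The improvement lemma

**Lemma 4.** *Put $N=N(L)$ and $V=V(L,w)$. Let $u\in\mathbb N^n$, and suppose its real fibre contains a point $x$ with $w(x-u)>V(1-1/N)$. Then there is $h\in L$ with*
$$u+h\ge0,\qquad \deg h\le N,\qquad 0<w(h)\le V.$$
*In particular, consecutive values of $w$ on a fibre differ by at most $V$.*

*Proof.* For $y\in K$ let $\psi(y)=\max\{w(\xi):\xi\ge0,\ \sum \xi_ia_i=y\}$. This function is concave and homogeneous. Triangulate the upper boundary of the lifted polytope. For each maximal simplex $\sigma$, let $\psi_\sigma\ge\psi$ be the linear function that agrees with $\psi$ on the cone over $\sigma$. Put $\rho_\sigma(i)=\psi_\sigma(a_i)-w_i\ge0$.

The pyramids with apex $(a_i,w_i)$ over the lifted simplices have disjoint interiors. Hence
$$\sum_\sigma N_\sigma\rho_\sigma(i)\le V\quad\text{for all }i.\tag{1}$$
Moreover,
$$\sum_iu_i\rho_\sigma(i)\ge w(x-u)>V(1-1/N)\quad\text{for all }\sigma.\tag{2}$$

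Fix a generic $\theta\in\Gamma\otimes\mathbb R$. A *state of type $\sigma$* is an element $q\in\Gamma$ such that $q+\theta$ lies in the open parallelepiped spanned by $a_\sigma$. These are the residues familiar from Gomory's group relaxation. There are $N_\sigma$ states of type $\sigma$, and $N$ states in all.

Take $u_i$ *tokens* with label $i$. Such a token *fits* the states of type $\sigma$ if $\rho_\sigma(i)>0$. Consider a nonempty set of types, with $M\le N$ states in total, and suppose that exactly $t$ tokens fit at least one of them. Multiply (2) by $N_\sigma$, sum over these types and apply (1). This gives $t>M(1-1/N)\ge M-1$. By Hall's theorem we can assign distinct fitting tokens to all the states.

Suppose the state $q$ has type $\sigma$ and its token has label $i$. The point $q+\theta+a_i$ lies in the interior of the cone over some $\sigma'$. Taking integer parts of its coordinates gives
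$$q+a_i=q'+\sum r_ja_j,$$
where $q'$ is a state of type $\sigma'$ and $r\in\mathbb N^{\sigma'}$. For small $\varepsilon>0$,
$$\psi(q'+\theta)+w(r)=\psi(q+\theta+a_i)\ge\psi(q+\theta+\varepsilon a_i)+(1-\varepsilon)w_i>\psi(q+\theta)+w_i,$$
where the last step uses $\rho_\sigma(i)>0$.

The map $q\mapsto q'$ has a cycle. Let $h$ be the sum of the vectors $r-e_i$ along it. Then $h\in L$ and $w(h)>0$. The cycle uses at most $N$ tokens, all distinct, so $u+h\ge0$ and $\deg h\le N$. Finally, $w(h)\le V$ by (V4). ∎

**Lemma 5 (equality).** *Suppose two consecutive values of $w$ on a fibre differ by $V>0$, and fix an index $*$. Then these values are attained at points $p$ and $p+C$ with $L_{\operatorname{supp}C\cup\{*\}}=\mathbb ZC$.*

*Proof.* Normalize so that $\chi=1$ and $w\in[0,1]^n$. Put $T=\{i:w_i=0\}$ and $T'=\{i:w_i=1\}$. Lemma 4, applied at a point $u$ with the lower value, gives $h$ with
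$$V\le w(h)\le\deg h\le N\le V.$$
The fibre $\mathcal F_b$ of $h^-$ embeds in the given fibre by adding $u-h^-$. On $\mathcal F_b$ the form $w$ takes exactly the values $0$ and $N$, so each of its points is supported in $T$ or in $T'$. By the equality case of (V4), the cones over $a_T$ and $a_{T'}$ meet only in the ray through $b$.

Choose $U\subset T$ and $U'\subset T'$, each indexing independent vectors whose cone contains $b$ in its relative interior. If some point of $\mathcal F_b$ involves $*$, we can and do arrange that $*\in J:=U\cup U'$.

By (V2), Lemma 4 applies to $L_{T\cup U'}$ and yields a point of $\mathcal F_b$ supported on $U'$. Applied next to $L_{J}$ and $-w$, it yields a point supported on $U$. Let $C$ be the first point minus the second. The spans of $a_U$ and $a_{U'}$ meet in a line, and $w$ has no intermediate values. So $L_J=\mathbb ZC$.

It remains to exclude the case that $*\notin J$ and $a_*$ lies in the span of $a_J$. Since $N(L_J)=\deg C=N$, the point $a_*$ would lie in both $\mathbb Za_J$ and $\operatorname{conv}a_J$. So $L$ would contain a vector $h'=e_*-\alpha+sC$, with $\alpha$ a probability vector on $J$ and $0\le s<1$. If $s>0$, the entries of $C^-+h'$ are integers greater than $-1$. If $s=0$, then $\alpha$ is a unit vector and one of $C^\pm+h'$ is nonnegative. Either way a point of $\mathcal F_b$ involves $*$, a contradiction. ∎

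## 4. Proof of Theorem 2

We may assume $N\ge2$. For $w=e_j$ the lifted polytope is a pyramid of height one over $\operatorname{conv}(a_i:i\ne j)$, so $V\le N$. Lemma 4 therefore gives
$$s\in S,\quad s-\lambda a_j\in K,\quad\lambda>N-1\quad\Longrightarrow\quad s-a_j\in S.\tag{3}$$

Let $i\ge1$ and $\mu=\deg b-i>(d+1)(N-1)$. We show that the inclusion of the $(i-1)$-skeleton $Y$ into $\Delta_b$ is null-homotopic, so that $\beta_{i,b}=0$.

Fix a triangulation of $P$ with vertices among the $a_j$. It writes each $z\in\mu P$ as $\sum\lambda_j(z)a_j$, with continuous nonnegative coefficients of which at most $d+1$ are nonzero. Some coefficient exceeds $N-1$. Let $\rho(z)$ be the probability vector proportional to $(\max(\lambda_j(z)-N+1,0))_j$.

For a face $F$ of $Y$, the set
$$D_F=\Bigl\{z\in\mu P:\ b-\sum_{j\in F}a_j-z\in K\Bigr\}$$
is nonempty and convex, and it grows as $F$ shrinks. For $z\in D_F$, repeated use of (3) shows that $F\cup\operatorname{supp}\rho(z)\in\Delta_b$.

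Fix $0<\varepsilon<1/n$. For $x\in|Y|$, let $g(x)$ be the probability vector proportional to $(\max(x_j-\varepsilon,0))_j$. Take a partition of unity $(\varphi_F)$ subordinate to the open sets $\{x:x_j<\varepsilon\text{ for all }j\notin F\}$. Choose $z_F\in D_F$ and put $f=\sum\varphi_Fz_F$. Then $f(x)\in D_{\operatorname{supp}g(x)}$.

Linear homotopies in $\Delta_b$ now join the inclusion to $g$, and $g$ to $\rho\circ f$. The last map factors through the convex set $D_\emptyset$. This proves the first bound.

For the second bound, delete the idle indices. It suffices to show that then $d+1\le2N-1$. We enlarge a set $J$ while maintaining
$$N(L_J)\ge2,\qquad\dim\operatorname{span}a_J\le2N(L_J)-1.$$
A minimal dependent set has these properties. If $J\ne[n]$, take a minimal $J'\supset J$ with $L_{J'}\neq L_J$, and put $k=|J'\setminus J|$. The dimension grows by $k-1$. The lattice $L_{J'}/J$ is generated by one vector, of degree $e\ge k/2$.

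If $e\ge2$, the volume grows by at least $2(e-1)\ge e$, by (V3). If $e=1$ and $k=2$, we have added two distinct points at the same height over the span of $a_J$, so the volume grows by at least $1$. If $k=1$, the dimension is unchanged. In every case the properties persist. ∎

## 5. Fibres of large degree

From now on $n$ is fixed and we consider sequences of lattices, fibres and points. All limits are taken along a fixed nonprincipal ultrafilter. Thus bounded sequences converge, and choices from a finite set may be regarded as constant. We write $p\gtrsim q$ if $p\ge\varepsilon q$ for a fixed $\varepsilon>0$, coordinatewise for vectors.

Let $\mathcal F$ be a fibre of degree $m\to\infty$ with $m\gtrsim N=N(L)$. An index $i$ is *heavy* if $x_i\gtrsim m$ for some $x$ in the real fibre, and *light* otherwise. Let $W$ be the set of heavy indices. Fix $x^\circ$ in the real fibre with $x^\circ_i\gtrsim m$ for all $i\in W$.

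Let $L_0$ be the fixed lattice of all constant vectors that belong to $L_W$. Let $\pi:\mathbb R^W\to\mathbb R^W/\mathbb RL_0$ be the projection, and put $Q=\operatorname{conv}(\pi e_i:i\in W)$. A point $x$ of the real fibre *lies over* $\pi(\lim x/m)$. The points of $Q$ so obtained form a convex set $D$, which meets the relative interior of $Q$.

For $z\in Q$, let $\tau(z)\subset W$ index the points $\pi e_i$ in the smallest face containing $z$. Rounding a vector of $\mathbb RL_0$ gives:

**(A)** If $p\in\mathcal F$ lies over $z$, then by adding an element of $L_0$ supported on $\tau(z)$ we can make $p_i\gtrsim m$ for all $i\in\tau(z)$.

**Lemma 6.** *Suppose there is $u\in\mathcal F$ such that no $p\in\mathcal F$ has both $\operatorname{supp}p\supset\operatorname{supp}u$ and $p_i\gtrsim m$ for all $i\in W$. Then $\dim D\le1$, and $L_W/L_0$ is $0$ or $\mathbb Z$.*

*Proof.* We round as in [CGST]. Project $L$ to the light coordinates. Decompose the projection of $x^\circ-u$ sign-compatibly into at most $n$ primitive vectors of minimal support in the projected lattice, with coefficients $\lambda_k>0$ (cf. [S1, Lemma 4.10]). Lift these vectors to $v_k\in L$, and put
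$$p=u+\sum(\lceil\lambda_k\rceil-1)v_k.$$
The light coordinates of $p$ are nonnegative, and positive wherever those of $u$ are.

If all $v_k$ were within $o(m)$ of $\mathbb RL_W$, and $L_W$ had a basis of vectors of length $o(m)$, we could move $p$ by $L_W$ to within $o(m)$ of $x^\circ$. This is excluded by the hypothesis. Hence there are $J\supset W$ and $M\subset L_W$ with
$$L_J=M\oplus\mathbb Zv,\qquad\operatorname{dist}(v,\mathbb RM)\gtrsim m.$$
Here either $v=v_k$ and $M=L_W$, or $J=W$ and $v$ is the longest vector of a reduced basis of $L_W$.

By (V1) and (V2), $m\det M\lesssim\det L_J\lesssim N\lesssim m$. So $\det M$ is bounded, $M=L_0$, and $\det L_J\asymp\det L$.

Choose a maximal set $I\subset[n]\setminus J$ of coordinates that are independent on $L$. Choose $I'\subset J$ giving a largest maximal minor of $L_J$. The minor of $L$ on $I\cup I'$ is a nonzero multiple of this one, so it is $\asymp\det L$. By Cramer's rule, $|x|\lesssim|x_{I\cup I'}|$ on $\mathbb RL$. Subtracting a vector of $\mathbb RL_J$ to make $x_{I'}=0$, we get $\operatorname{dist}(x,\mathbb RL_J)\lesssim|x_I|$.

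The indices in $I$ are light. So differences of points of the real fibre are within $o(m)$ of $\mathbb RL_0+\mathbb Rv$, and $\dim D\le 1$. ∎

Call $\mathcal F$ *split* if there are disjoint sets $T,T'$ such that each limit $\lim p/m$ with $p\in\mathcal F$ is supported in $T$ or in $T'$, and both cases occur.

Lemma 6 applies to a split fibre. Together with (A), it shows that $D=[z,z']$, where $\tau=\tau(z)\subset T$ and $\tau'=\tau(z')\subset T'$. The open segment lies in the relative interior of $Q$. Every point of $\mathcal F$ lies over $z$ or $z'$.

**Lemma 7.** *Suppose $\beta_{i,b}\ne0$, where $m=\deg b\to\infty$ and $m\gtrsim N$. Then $D=[z,z']$ with $\tau(z)$ and $\tau(z')$ disjoint. If $Z\subset[n]$ meets both of these sets, there are $F\subset[n]\setminus Z$ and $F'\subset Z$ such that*
$$b'=b-\sum_{j\in F}a_j,\qquad b''=b'-\sum_{j\in F'}a_j$$
*have the following properties.*

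1. *The restriction $\Delta'=\Delta_{b'}|_Z$ has $\tilde H_{i-1-|F|}(\Delta')\neq0$.*
2. *The fibre of $b''$ is split, with the same $W,L_0,z,z'$.*

*Proof.* The complex $\Delta_b$ is not a cone, so Lemma 6 applies. By (A), each facet contains $\tau(y)$ for some $y\in D$, and $\tau(y)=W$ for interior points $y$ of $Q$. Since $\Delta_b$ is not a cone, $D$ must have two endpoints on disjoint faces.

Apply the exact sequence relating a complex to the deletion and the link of a vertex, successively for all vertices outside $Z$. This gives $F$ with property 1.

Pick $j\in Z\cap\tau(z)$ and $k\in Z\cap\tau(z')$. Then $\Delta'$ is the union of the stars of $j$ and $k$. If their intersection were the star of $\{j,k\}$, then $\Delta'$ would be acyclic. So there is $F'$ such that $F'\cup\{j\}$ and $F'\cup\{k\}$ are faces but $F'\cup\{j,k\}$ is not.

Thus $\mathcal F_{b''}$ has a point involving $j$, a point involving $k$, and no point involving both. By (A), its points lie over $z$ and $z'$ only, and both occur. A midpoint of two such points, adjusted by $\mathbb RL_0$, shows that its heavy set is still $W$. ∎

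Now let $\mathcal F$ be split, and choose $u,u'\in\mathcal F$ over $z,z'$. Put
$$\Xi=\{\zeta\in\mathbb R^{\tau\cup\tau'}:\ \pi\zeta=z'-z,\ \ \zeta\le0\text{ on }\tau,\ \ \zeta\ge0\text{ on }\tau'\}.$$
This polyhedron is bounded because the two faces are disjoint. It contains $\lim(u'-u)/m$, which has degree $1$. Fix a vertex $\zeta$ with $\gamma:=\deg\zeta\ge1$, and put $U^\pm=\operatorname{supp}\zeta^\pm$.

The vectors $\pi e_i$ with $i\in U^-\cup U^+$ are independent. Extend them to a basis of $\mathbb R^W/\mathbb RL_0$ indexed by $B\subset W$. Define a linear form $w$ on $\mathbb R^n$ as follows: it vanishes on $L_0$ and on the light coordinates, and it has weight $1$ on $U^+$ and weight $0$ on $B\setminus U^+$.

Call $p\in u+\mathbb RL$ *admissible* if its light coordinates are nonnegative. Its *level* is $\lim w(p-u)/m$. Thus $u'$ has level $\gamma$. We have three facts.

**(G1)** If $p$ is admissible and has finite level, then its light coordinates are $o(m)$, and $\pi(p_W/m)$ converges to a point of the line through $z$ and $z'$.

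To see this, adjust $p$ by $\mathbb RL_0$ so that $p-x^\circ\perp L_0$. We may assume $|p-x^\circ|\gtrsim m$. For a small fixed $\varepsilon$, the point at distance $\varepsilon m$ from $x^\circ$ towards $p$ lies in the real fibre. So the direction of $p-x^\circ$ tends to an element of $\mathbb RL_0+\mathbb R\zeta$ outside $\mathbb RL_0$. The form $w$ does not vanish there. Hence $|p-x^\circ|=O(m)$, and (G1) follows.

**(G2)** No admissible $p\in u+L$ has level in $(0,\gamma)$.

Otherwise, by (G1), an adjustment by $L_0$ would give a point of $\mathcal F$ over the open segment.

**(G3)** If $h\in L\setminus\mathbb RL_0$ has nonnegative light coordinates, then $\lim|w(h)|/m\ge\gamma$.

Indeed, $w(h)\neq0$ by (G1). Now apply (G2) to $u+\mathbb Nh$ or $u'+\mathbb Nh$.

We also note that
$$L_R=\mathbb ZC,\quad R\cap W=B\quad\Longrightarrow\quad|w(C)|\le\deg C\le N.\tag{4}$$

**Proposition 8.** *A split fibre satisfies $\gamma m\le(1+o(1))N$. Consequently, if $N\to\infty$, all Betti degrees and all degrees of Markov moves are at most $(1+o(1))N$.*

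*Proof.* If $L_W\ne L_0$, then $L_B$ has rank one. Apply (G3) and (4) to its generator.

If $L_W=L_0$, then $w$ descends to $\bar L=L/W$. We claim that
$$V(\bar L,w)\le N.\tag{5}$$
Put $M=L_{B\cup([n]\setminus W)}$. Then $M/B$ has finite index in $\bar L$. Form $\tilde M$ from $M$ by merging $U^+$ into one index and $B\setminus U^+$ into another. On $M$, the coordinate of the first new index is $w$. So the points of the configuration of $\tilde M$, with that one omitted, are the points of $M/B$ lifted by $-w$, with the same normalization of volume. By (V2) and (V3),
$$V(\bar L,w)\le V(M/B,w)\le N(\tilde M)\le N.$$

Every point of the $\bar L$-fibre containing the images of $u$ and $u'$ lifts to an admissible point. By (G2), two consecutive values of $w$ on this fibre differ by at least $(\gamma-o(1))m$. Lemma 4 and (5) give the first assertion. The second follows from Lemma 7 with $Z=[n]$. ∎

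## 6. The near-extremal case

In this section $N\to\infty$.

**Lemma 9.** *Suppose that $a_R$ spans, that $L_R=\mathbb ZC$, and that $\deg C\sim N$. Then $\Gamma=\mathbb Za_R$, and $L$ has a basis consisting of $C$ and vectors*
$$h_j=e_j-\alpha^j+s_jC\qquad(j\notin R),$$
*where $s_j\in\mathbb R$ and $\alpha^j\in\mathbb R^R$ converges to a probability vector. Each $s_j$ may be changed by any integer.*

*Proof.* We have $N\ge[\Gamma:\mathbb Za_R]\deg C$, so the index is one and integral vectors $h_j$ exist. Write $a_j=\sum_{i\in R}\alpha_ia_i$. Then $\sum\alpha_i=1$, and $\alpha$ is determined modulo $\mathbb RC$.

A pyramid with apex $a_j$ over a facet of $\operatorname{conv}a_R$ visible from $a_j$ has volume at most $N-\deg C=o(N)$. Computing these volumes as minors gives
$$\alpha_i\ge-o(1)\ \text{ if }C_i=0,\qquad C_k\alpha_i+|C_i|\alpha_k\ge-o(N)\ \text{ if }C_i<0<C_k.$$
Normalize $\alpha$ so that the minimum of $\alpha_k/C_k$ over the indices with $C_k\gtrsim N$ is zero. Then $\alpha_i\ge-o(1)$ whenever $C_i<0$.

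Choose $i_0$ with $-C_{i_0}\gtrsim N$. For the remaining indices $k$ we get $\alpha_k\ge-o(1+|\alpha_{i_0}|)$. Since the entries sum to $1$, the entry $\alpha_{i_0}$ is bounded, and $\alpha\ge-o(1)$. ∎

Put $h_j=0$ and $s_j=0$ for $j\in R$, and let $L'$ be the lattice generated by the $h_j$. We call such a basis a *tower* if there is a retraction $r:[n]\to R$ with
$$h_j=e_j-e_{r(j)}+s_jC+o(1),\qquad s_j\to0,\qquad s_jC_{r(j)}\to0.\tag{6}$$
The sets $r^{-1}(i)$ are the *clusters*, and $i$ is the *representative* of its cluster.

Let $j,j'$ lie in one cluster and put $\ell=s_{j'}-s_j$. Then
$$h_{j'}-h_j=e_{j'}-e_j+\delta,\qquad\delta=\ell C+o(1)\in\mathbb Z^R.\tag{7}$$
By integrality, $\delta_k=0$ if $\ell C_k\to0$, and $\delta_k\sim\ell C_k$ otherwise. If $\ell N\to0$, then $a_j=a_{j'}$, and we arrange that $\ell=0$.

In each cluster choose a *top* and a *bottom*, with largest and smallest $s_j$ respectively. The difference $\ell_i$ of these two values is the *length* of the cluster. If $\ell_i=0$, take both to be the representative. This is the case whenever $|C_i|\gtrsim N$.

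**Lemma 10.** *A representative $i$ may be replaced by any $j$ in its cluster. The clusters, $L'$ and the coset $C+L'$ are unchanged. The entries of $C$, indexed by clusters, and the differences $\ell$ change by factors $1+o(1)$.*

*Proof.* For $x\in\mathbb R^R$ put $\Phi x=x+x_ih_j$. This vector is supported on the new representatives. We replace $C$ by $\Phi C$, and each $\delta$ in (7) by $\Phi\delta$. The claim about $\Phi C$ follows from (7) and $s_jC_i\to0$.

By (6), $(1+s_jC_i)h_j=s_j\Phi C+O(1)$. Write $\delta=\ell C+\epsilon$, so that $\epsilon=o(1)$ and $\epsilon_i=O(\ell C_i)$. Then
$$\Phi\delta=\Bigl(\ell+\frac{\epsilon_is_j}{1+s_jC_i}\Bigr)\Phi C+o(1),$$
and the coefficient is $(1+o(1))\ell$. ∎

**Proposition 11.** *Let $\mathcal F$ be split with $m\sim N$, and suppose its real fibre contains a strictly positive point. Let $\zeta,u,w$ be as in §5, so that $\gamma=1$ by Proposition 8. Then $L$ has a tower with $C/N\to\zeta$ and the following properties, where $Z$ is the set of indices that form one-element clusters.*

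* **(a)** *A representative $i$ is the top of its cluster if $C_i<0$, and the bottom if $C_i\ge0$.*
* **(b)** *There are $p,p'\in\mathcal F$ over $z,z'$, supported on tops and on bottoms respectively, with $p'-p\in C+L'$, $p\gtrsim C^-$ and $p'\gtrsim C^+$.*
* **(c)** *For each $q\in\mathcal F$, the set $Z\cap\operatorname{supp}q$ lies in $\operatorname{supp}p$ or in $\operatorname{supp}p'$.*
* **(d)** *If $F'\subset Z$ and $q$ lies in the fibre of $u+\sum_{j\in F'}e_j$, then $\lim w(q-u)/N$ is an integer.*

*Proof.* We use induction on $n$.

**Step 1: finding $C$.** We construct the following data.

1. A basis as in Lemma 9, with $R\cap W=B$, $w(C)\sim N$ and all $s_j\to0$.
2. Admissible points $y,y'\in u+L$ of levels $0$ and $1$, with $y'-y\in C+L'$, such that $y\gtrsim C^-$ and $y'\gtrsim C^+$ on the light coordinates.

*Case I: $L_W\ne L_0$.* Let $C$ generate $L_B$, with $w(C)>0$. Then $w(C)\sim N$ by (G3) and (4). Put $y=u$ and $y'=u+C$.

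In the other two cases $L_W=L_0$. Let $*$ be the merged index of $\bar L=L/W$, put $\bar N=N(\bar L)$, and let $\chi$ be as in (V4) for $(\bar L,w)$. By (5), $\chi\bar N\le N$. By (G2), some Markov move $\bar g$ of $\bar L$ leads from a point $\bar y$ of level at most $0$ to a point of level at least $1$.

*Case II: $\bar N$ is bounded.* Then $\bar L$ and $\bar g$ are constant, and $w/N$ converges on $\bar L$ to a form $w_\infty$ with $V(\bar L,w_\infty)\le1$. Translate the fixed fibre of $\bar g^-$ by $\bar y-\bar g^-$. On it, the levels are the values of $w_\infty$ up to a constant. By (G2) and Lemma 4, the levels $0$ and $1$ occur and are consecutive, and $V(\bar L,w_\infty)=1$.

Lemma 5 gives two points of these levels whose difference $\bar C$ generates $\bar L_{\operatorname{supp}\bar C\cup\{*\}}$. The lattice $L_{B\cup(\operatorname{supp}\bar C\setminus\{*\})}$ has rank one, and a generator $C$ maps to a positive multiple of $\bar C$. By (4) it maps to $\bar C$ itself. Lift the two points to $y$ and $y'=y+C$.

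*Completion of Cases I and II.* Extend $B\cup\operatorname{supp}C$ to a spanning set $R$ with $L_R=\mathbb ZC$. We may assume $y_i\ge1$ for every added index $i$. Indeed, by Lemma 9 the coefficient of $a_i$ in each $a_j$ is $0$ or $1$, and it is $0$ for $j\in W$. The coefficient of $a_i$ in $\sum y_ja_j$ is positive, because the real fibre has a strictly positive point. So $i$ can be replaced by a light index in $\operatorname{supp}y$.

Take $|s_j|\le\frac12$. If $\lim s_j>0$, the light coordinates of $y+h_j$ are nonnegative. On $\operatorname{supp}C$ this holds because $y\ge C^-$ there, so that these coordinates are integers greater than $-1$. On the added indices it holds because $y_i\geq 1$. The level of $y+h_j$ is $\lim s_j$, contradicting (G2). If $\lim s_j<0$, use $y'+h_j$ in the same way. Hence $s_j\to0$.

*Case III: $\bar N\to\infty$.* Proposition 8 for $\bar L$ gives
$$(1-o(1))N\le w(\bar g)\le\chi\deg\bar g\le(1+o(1))\chi\bar N\le(1+o(1))N.$$
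Let $\bar{\mathcal F}$ be the fibre of $\bar q=\min(\bar y,\ \bar g^-+(1,\dots,1))$. Its degree is $\sim\bar N$. Its real fibre has a strictly positive point, because this holds for $\bar y$ and $\operatorname{supp}\bar q=\operatorname{supp}\bar y$.

Represent $w/\chi$ by weights in $[0,1]$. The display and (G2) show that $\bar{\mathcal F}$ is split, with $T$ and $T'$ the sets of indices whose weights tend to $0$ and $1$. Since $|W|\ge2$, the induction hypothesis applies. It gives a tower for $\bar L$ with $w(\bar C)\sim\chi\bar N\sim N$, and points $\bar p,\bar p'$ as in (b). Add $\bar y-\bar q$ to these points and lift them to $y,y'$.

By (G3) and $\chi=o(N)$, no vector $e_i-e_*$ with $i\ne *$ lies in $\bar L$. So if $*$ is not a representative, the entry of $\bar C$ at its representative is $o(\bar N)$. By Lemma 10 we can then make $*$ a representative. This preserves $w(\bar C)\sim N$ and the inequalities $\bar p\gtrsim\bar C^-$ and $\bar p'\gtrsim\bar C^+$ off $*$.

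Put $R=B\cup(\bar R\setminus\{*\})$. Then $a_R$ spans, and as in Case II a generator $C$ of $L_R$ maps to $\bar C$. Choose each $h_j$ in Lemma 9 so that its image lies in $\bar L'$. That image is $0$ or $\bar h_j$, so it has degree $o(\bar N)$. Hence $w(h_j)=o(N)$, which means $s_j\to0$. Also $y'-y\in C+L'$. This completes the construction.

In all cases, (G1) applied to $y$ and $y+\varepsilon C$ shows that $\lim C/N$ lies in $\mathbb RL_0+\mathbb R\zeta$. This limit is supported on $B$ and has $w$-value $1$, so it equals $\zeta$.

For heavy $j\notin B$, a fixed positive multiple of $h_j$ differs from a fixed element of $L_0$ by an element of $L_R=\mathbb ZC$. That element has length $o(N)$, so it is zero. Thus $h_j$ is a constant vector in $\mathbb RL_0$, and $s_j=O(1/N)$.

**Step 2: the basis is a tower.** Fix $j\notin R$. By symmetry assume $s=s_j\ge0$. Say that $j$ is *attached* to $i$ if $\alpha^j_i\to1$ and $sC_i\to0$. If $j$ is not attached to $i$, integrality of $sC_i-\alpha^j_i$ gives
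$$(h_j^-)_i\lesssim sC_i^-.\tag{8}$$

Suppose that $j$ is light and is attached to no light index. By (8), $y+kh_j$ is admissible for $0\le k\le\varepsilon\min(N,1/s)$. If $sN\to\infty$, this contradicts (G2). If $sN$ is bounded, it contradicts (G1).

Suppose that $j$ is heavy and unattached. By (8), $h_j^-$ is supported on $U^-\subset\tau$. Since $h_j\in\mathbb RL_0$ and $\tau$ indexes a face, $h_j^+$ is also supported on $\tau$. But a positive entry of $h_j$ other than the one at $j$ must lie in $U^+\subset\tau'$. So $h_j=e_j-e_i$ for some $i$, and we may take $s_j=0$ and $\alpha^j=e_i$.

We therefore have a tower in which every cluster is entirely heavy or entirely light.

**Step 3: levels are integers.** Write $q[i]$ for the sum of the coordinates of $q$ over the cluster of $i$, and put
$$\Theta(q)=\sum_{i\in R\text{ light}}\ell_i\,q[i].$$
Suppose that $q,q'$ have nonnegative light coordinates and that $q'-q\in tC+L'$. Put $E=\Theta(q)+\Theta(q')$. Expanding $q'-q$ in the tower basis and using (7), we get
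$$(q'-q)[k]=(t+O(E))\,C_k\qquad(k\in R\setminus(U^-\cup U^+)),\tag{9}$$
$$\frac{w(q'-q)}N=t+\sum_{j\text{ light}}(q'_j-q_j)s_j+o(|t|+E).\tag{10}$$
Since $\ell_kC_k\to0$, equation (9) implies
$$\ell_k\,(q'-q)[k]=o(|t|+E)\qquad(k\in R\text{ light}).\tag{11}$$

Let $j$ be light, let $j'$ be the top of its cluster, and suppose $\ell=s_{j'}-s_j>0$. The point $y+k(h_{j'}-h_j)$ is admissible for $0\le k\le\min(y_j,\varepsilon/\ell)$, and its level is $\lim k\ell$. By (G2), $y_j(s_{\rm top}-s_j)\to0$. Likewise $y'_j(s_j-s_{\rm bottom})\to0$.

Take $(q,q')=(y,y')$, so that $t=1$. By these limits and (11), the sum in (10) equals $-\Theta(y)+o(1+E)$. The left side of (10) tends to $1$, so $\Theta(y)=o(1+E)$. By (11) the same holds for $\Theta(y')$. Hence both are $o(1)$.

Now (10) and (11) give the following for any pair $q,q'$ as above:
$$\Theta(q)=o(1),\ \ w(q'-q)=O(N)\quad\Longrightarrow\quad\Theta(q')=o(1),\ \ \lim w(q'-q)/N=t.$$
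So $\Theta=o(1)$ on $\mathcal F$. The points of $\mathcal F$ over $z$ are those in $y+L'$, and the points over $z'$ are those in $y+C+L'$. One-element clusters do not contribute to $\Theta$, so (d) follows. By (9), every $q\in\mathcal F$ over $z$ satisfies
$$q[k]\ge(1-o(1))|C_k|\qquad(C_k<0,\ k\notin U^-).\tag{12}$$

**Step 4: pushing to the tops.** Use Lemma 10 to arrange (a). Take any $q\in\mathcal F$ over $z$, and use (A) to make its coordinates in $\tau$ be $\gtrsim N$. Then repeat the following operation. Among the clusters in which $q$ is nonzero off the top, choose one with $|C_i|$ maximal, and move one unit to its top by adding a vector (7).

The negative entries of $\delta$ occur at representatives $k$ with $C_k<0$ and $|C_k|>|C_i|$, and they have size $o(|C_k|)$. In those clusters all the mass already sits at the representative. So the move is possible as long as $q[k]\gtrsim|C_k|$.

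For $k\notin U^-$ this is (12). For $k\in U^-$, observe that the moves raise the masses of the clusters of $U^+$ by $\gtrsim N\sum\ell$. These masses stay $o(N)$, because $q$ stays over $z$. Hence $\sum\ell=o(1)$, and $q[k]$ changes only by $o(N)$.

The process terminates: moves with $\ell>0$ raise those masses, and the other moves reduce the mass off the tops. It ends at a point $p$ supported on tops, with $p\gtrsim C^-$. By Lemma 10 the tops are independent modulo $L'$, so $p$ does not depend on $q$.

Coordinates $k\in Z$ with $C_k\ge0$ never decrease during the moves, and those with $C_k<0$ are positive in $p$. The symmetric process over $z'$ gives $p'$. This proves (b) and (c). ∎

## 7. Proof of Theorem 1

Suppose there is a sequence of counterexamples with $n$ fixed and $N\to\infty$. We may assume that no index is idle. The points $a_j$ are distinct. Choose $\beta_{i,b}\ne0$ with $m-i>N-c$, where $m=\deg b$. By Proposition 8, $m\sim N$.

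Lemma 7 provides $W,L_0,z,z'$, and these determine $\Xi$. Fix a vertex $\zeta$ of $\Xi$ of degree at least $1$, and define
$$Z=\operatorname{supp}\zeta\ \cup\ \{k:\ N_\sigma=o(N)\text{ for every simplex }\sigma\not\ni k\}.$$
Take $F,F',b',b''$ from Lemma 7.

Let $G$ index the generators on the smallest face of $K$ containing $b''$. For the lattice $L_G$, the fibre of $b''$ is split and its real fibre has a strictly positive point. Proposition 8 and (V2) give $N(L_G)\sim N$. So Proposition 11 yields a tower for $L_G$ with $C/N\to\zeta$.

**Claim.** *For any such tower, $Z$ is the set of one-element clusters, and $Z\subset\operatorname{supp}C$.*

Extend $R$ to a set $R^+$ that spans $\Gamma\otimes\mathbb R$ and has $L_{R^+}=\mathbb ZC$, and apply Lemma 9. For $j\notin G$, the vector $\alpha^j$ has a nonzero integer entry at some added index $r(j)$, so $\alpha^j\to e_{r(j)}$. For $j\in G$ we can take $\alpha^j\to e_{r(j)}$ by (6). On $R^+$ put $r(j)=j$ and $\alpha^j=e_j$. Then
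$$N_\sigma/N=|\det(C/N,\ \alpha^j:j\in\sigma)|\longrightarrow|\det(\zeta,\ e_{r(j)}:j\in\sigma)|.$$

It follows that an index $k\notin\operatorname{supp}\zeta$ belongs to $Z$ exactly when no other index has the same image under $r$. If such a $k$ had $C_k=0$, it would be idle. Finally, the clusters of $\operatorname{supp}\zeta$ have length zero, so they have one element each because the points are distinct. This proves the claim.

By the claim, $F'\subset G$. By Proposition 11(d), no point of $\mathcal F_{b'}$ lies over the open segment $(z,z')$. So $\mathcal F_{b'}$ is also split. Apply Proposition 11 to it, obtaining a tower and points $p,p'$. The claim holds for this tower as well.

By (c), the complex $\Delta'=\Delta_{b'}|_Z$ is the union of the two nonempty simplices $Z\cap\operatorname{supp}p$ and $Z\cap\operatorname{supp}p'$. It is not acyclic, so these simplices are disjoint and the homology is in degree $0$. Therefore $|F|=i-1$, and
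$$m-i=\deg b'-1.\tag{13}$$

**We show that $\deg b'\le\deg C$.** Clusters with several elements have positive length, so their tops and bottoms differ. Let $H$ consist of their bottoms, together with the indices $k\in Z$ that have $C_k>0$. By (b) and the disjointness just shown, $p'$ is supported on $H$ and $p$ vanishes on $H$. By (a), $H\cap R=\{k\in R:C_k\ge0\}$.

Comparing coordinates outside $R$ and using (a), we find
$$p'-p=C-\sum f_k\,(h_{{\rm top}(k)}-h_{{\rm bottom}(k)}),\qquad f_k\ge0,$$
where the sum runs over the clusters with several elements. Now add up the coordinates in $H$. The left side gives $\deg b'$, and $C$ gives $\deg C$.

By (7), each vector in parentheses gives $\deg\delta-1$. This is nonnegative, because $\delta$ is a nonzero integer vector with coordinate sum zero. Hence
$$\deg b'\le\deg C.\tag{14}$$

**We show that $\deg C\le N-c+1$.** Put $J=\operatorname{supp}C$. We first check that no $a_j$ with $j\notin J$ lies in $\operatorname{conv}a_J$. Such a $j$ would belong to the cluster of some $k\in J$. Write $h_j=e_j-e_k+\delta$. Then $\delta\ne0$ and $\delta_k=0$, and $s_jC_k>0$ by (a).

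The representations of $a_j$ on $J$ are the vectors $e_k-\delta+sC$ with $s\in\mathbb R$. A probability vector of this form must have $sC_k\le0$, hence $ss_j\le0$. But then it is negative wherever $\delta$ is positive, which is impossible.

We can therefore pass from $[n]$ to $J$ by repeatedly deleting a vertex of the current convex hull. A deletion that lowers the dimension changes neither the degree nor the codimension. Any other deletion lowers the codimension by one and the degree by at least one. Thus
$$N-c\ge N(L_J)-1=\deg C-1.\tag{15}$$

Together, (13), (14) and (15) give $m-i\le N-c$, a contradiction. So $N_0(n)$ exists. By (V1), only finitely many lattices in $\mathbb Z^n$ have degree below $N_0(n)$. ∎
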